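\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\eps}{\epsilon}

\title[Isotopy, volume ratio, cone at infinity]{Isotopy, volume ratio, cone at infinity for manifolds with curvature bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Jiang and Li \cite{JL} estimated, in terms of the volume ratio, how far a closed manifold with sectional curvature $\ge1$ is from the round sphere. They left open whether its cone is the cone at infinity of a non-negatively curved manifold. We construct deformations of metrics that keep a lower sectional curvature bound, and prove the following.

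(1) If a closed $(n-1)$-manifold with $\sec\ge1$ contains $n$ points at mutual distances $>\pi/2$, for instance if its volume is almost maximal, then its metric can be deformed to a round one through metrics with $\sec\ge1$. The bound $\pi/2$ is sharp.

(2) If closed manifolds with $\sec\ge\kappa$ converge without collapsing to a smooth manifold, then their metrics are joined to the limit metric by paths with $\sec\ge\kappa-o(1)$.

(3) A closed positively curved manifold is, after rescaling, the cross section of a non-collapsed cone at infinity of a manifold with $\sec\ge0$ if and only if it is isotopic to the round sphere through positively curved metrics. When $\sec\ge1$ and the volume ratio $1-\delta$ is close to $1$, the factor $1-C(n)\delta^2$ suffices.
\end{abstract}

\maketitle

\section{Introduction}

Throughout the paper $n\ge3$, and $(\Sigma,h)$ is a closed connected Riemannian manifold of dimension $n-1$. Its cone is denoted by $C(\Sigma,h)$, and its volume ratio by
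\begin{equation}
v=\frac{\vol(\Sigma,h)}{\vol(S^{n-1}(1))}.
\end{equation}
Suppose that $\sec\ge1$. Otsu, Shiohama and Yamaguchi \cite{OSY} showed that $\Sigma$ is diffeomorphic, and Gromov-Hausdorff close, to $S^{n-1}(1)$ when $v$ is close to $1$. Grove and Wilhelm \cite{GWi} obtained a diffeomorphism as soon as $\Sigma$ contains $n-2\ge2$ points at mutual distances $>\pi/2$. Recently Jiang and Li, building on Petrunin's curvature integral bound \cite{Pet} and on \cite{BGP}, found estimates that are linear in $1-v$.

\begin{thm}[Jiang-Li {\cite[Theorems 1.4 and 1.7]{JL}}]\label{thm:JL}
Let $\sec(h)\ge1$ and $v=1-\delta$. Then
\begin{equation}\label{eq:JL}
\int_\Sigma\big(Scal-(n-1)(n-2)\big)\,d\vol\le C(n)\delta .
\end{equation}
If $\delta\le\delta(n)$, then $\Sigma$ is $1\pm C(n)\delta$ bi-Lipschitz to $S^{n-1}(1)$. Moreover there are points $p_a,p_a^*$, $1\le a\le n$, with $|p_ap_a^*|\ge\pi-C\delta$ and all their other mutual distances $\ge\pi/2-C\delta$.
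\end{thm}

They proved a similar integral bound for open manifolds with $\sec\ge0$. The two cases needed separate proofs, because it was not known which cones $C(\Sigma,h)$ occur at infinity of such manifolds \cite[Remark 1.9]{JL}. By Kapovitch \cite{Kap}, $\Sigma$ must be homeomorphic to a sphere. By Deruelle \cite{Der}, a simply connected $\Sigma$ with curvature \emph{operator} $\ge1$ does occur.

All the sphere theorems above compare $\Sigma$ with $S^{n-1}$ by a map. They do not say whether $h$ can be \emph{moved} to a round metric without losing its curvature bound. We will see that the question on cones is equivalent, up to scale, to this one. Under stronger curvature conditions such a deformation is given by the Ricci flow \cite{BS}. For sectional curvature this tool is missing, since the flow does not preserve $\sec>0$ (see \cite{BK}).

A metric isometric to $S^{n-1}(1)$ will be called \emph{round}. Our first result is a sphere theorem with a deformation as its conclusion.

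\begin{thm}\label{thm:sphere}
Let $\sec(h)\ge1$. Suppose that there are $p_1,\dots,p_n\in\Sigma$ with
\begin{equation}\label{eq:pack}
|p_ap_b|>\frac\pi2\quad\text{for }a\ne b.
\end{equation}
Then there is a smooth path of metrics with $\sec\ge1$ from $h$ to a round metric. In particular, there is $\eps(n)>0$ such that this holds whenever $v>1-\eps(n)$.
\end{thm}

\begin{remark}
The coordinate axes give $n$ points of $\bR P^{n-1}$ at mutual distance $\pi/2$, so the strict inequality in \eqref{eq:pack} is needed. No upper curvature bound is assumed.
\end{remark}

Next we replace the sphere by an arbitrary manifold. By Yamaguchi \cite{Yam}, the terms of a non-collapsing sequence with a smooth limit are eventually diffeomorphic to the limit. We show that the isotopy class of the metric is stable too.

\begin{thm}\label{thm:stab}
Let $(M_i,g_i)$ be closed $m$-manifolds with $\sec\ge\kappa$, $m\ge2$, converging in the Gromov-Hausdorff sense to a closed Riemannian $m$-manifold $(N,g_0)$. Then there are $\eps_i\to0$ and, for large $i$, diffeomorphisms $\iota_i:N\to M_i$ and smooth paths $g_{i,s}$, $0\le s\le1$, from $g_0$ to $\iota_i^*g_i$ with
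\begin{equation}
\sec(g_{i,s})\ge\kappa-\eps_i,\qquad -\eps_i\,g_{i,s}\le\partial_sg_{i,s}\le\eps_i\,g_{i,s}.
\end{equation}
\end{thm}

For cones we use two notions, one stronger and one weaker than being the cone at infinity of an $n$-manifold with $\sec\ge0$.

\begin{defn}
$C(\Sigma,h)$ is \emph{fillable} if some complete manifold with $\sec\ge0$ is isometric, outside a compact set, to the complement of a ball about the apex. It is \emph{smoothable} if it is a pointed Gromov-Hausdorff limit of complete $n$-manifolds with a common lower bound on sectional curvature.
\end{defn}

\begin{thm}\label{thm:cone}
Let $\sec(h)>0$.

(1) If $C(\Sigma,h)$ is smoothable, then $C(\Sigma,\lambda^2h)$ is fillable for all $0<\lambda<1$.

(2) The following are equivalent.
\begin{itemize}
\item[(a)] There is a path of metrics with $\sec>0$ from $h$ to a round metric.
\item[(b)] $C(\Sigma,\lambda^2h)$ is fillable for all small $\lambda>0$.
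\item[(c)] For some $\lambda>0$, $C(\Sigma,\lambda^2h)$ is the cone at infinity of a complete $n$-manifold with $\sec\ge0$.
\item[(d)] For some $\lambda>0$, $C(\Sigma,\lambda^2h)$ is smoothable.
\end{itemize}
\end{thm}

Condition (a) is a real restriction: it fails for the positively curved exotic spheres of \cite{HLY}. In the setting of Theorem \ref{thm:JL}, the rescaling that we need is of second order in the volume deficit.

\begin{thm}\label{thm:quant}
There are $\eps(n),C(n)>0$ with the following property. Let $\sec(h)\ge1$ and $v=1-\delta$, where $\delta<\eps(n)$. Then $C(\Sigma,\lambda^2h)$ is fillable for
\begin{equation}
0<\lambda\le1-C(n)\delta^2 .
\end{equation}
If $\sec(h)\ge1+3C(n)\delta^2$, then $C(\Sigma,h)$ itself is fillable.
\end{thm}

\begin{remark}
It follows that, for small $\delta$, inequality \eqref{eq:JL} is a consequence of the bound for open manifolds \cite[Theorem 1.2]{JL}, applied to a filling of $C(\Sigma,\lambda^2h)$.

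Three questions remain open here. We do not know whether (a) and $\sec(h)>1$ always make $C(\Sigma,h)$ fillable without rescaling. We do not know whether $v>1/2$ suffices in Theorem \ref{thm:sphere}. We also do not determine the sharp constant in \eqref{eq:JL}; compare \cite[Conjecture 1.14]{Li}.
\end{remark}

\textbf{About the proofs.}
The curvature of a convex combination of two metrics contains an error which is quadratic in the difference $\Gamma$ of their connections. Under a lower curvature bound alone, $\Gamma$ is not bounded. However, in distance coordinates its components are Hessians of semiconvex functions, and this can be used in two ways.

Under \eqref{eq:pack} there are convex functions on the cone whose gradients make obtuse angles. Then the error has a good sign, and the path in Theorem \ref{thm:sphere} consists of two straight segments of cone metrics. In general we find a single function $u$, small in $C^1$, whose Hessian dominates $\Gamma$. Adding a multiple of $du\otimes du$ to the metric then absorbs the error, and a conformal factor absorbs what is left. This proves Theorem \ref{thm:stab}. The same function gives almost round convex hypersurfaces in manifolds close to a cone, which leads to Theorem \ref{thm:cone}. For Theorem \ref{thm:quant}, adding a multiple of $du\otimes du$ turns $\sec\ge0$ into conditions that are preserved by convolution.

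Several ingredients come from earlier work. The sign of the Gauss formula for functions with obtuse gradients underlies Petrunin's corner surfaces \cite{Pet}. Deformations of cross sections through convex hypersurfaces were used by Grove and Wilhelm \cite{GWi2}. The control of $\Gamma$ in distance coordinates goes back to Perelman \cite{PerDC}. Closest to Section \ref{sec:quant} is the work of Hu \cite{Hu}. He bounds the quadratic terms by the Hessian of one convex function and corrects the metric so that its linearized Ricci tensor is non-negative, in order to estimate scalar curvature integrals. The map in Section \ref{sec:stab} is of the type used in \cite{OSY,Yam}. Convex hypersurfaces near smoothable cones appear in \cite{Kap}, and slowly varying cross sections appear, for Ricci curvature, in \cite{PerNeck,CN}.

Section 2 collects curvature formulas and the results we quote. Sections 3, 4, 5 and 6 prove Theorems \ref{thm:sphere}, \ref{thm:stab}, \ref{thm:cone} and \ref{thm:quant}, in this order. The curvature formulas are verified in the Appendix.

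\section{Preliminaries}

\subsection{Curvature of graphs and sums}
For symmetric bilinear forms $P,Q$ put
\begin{equation}
(P\wedge Q)(y,z)=\tfrac12\big[P(y,y)Q(z,z)+P(z,z)Q(y,y)\big]-P(y,z)Q(y,z).
\end{equation}
For a metric $g$ put $R_g(y,z)=\sec(y,z)\,(g\wedge g)(y,z)$. Inequalities between such expressions are meant for all $y,z$. We write $df^2$ for $df\otimes df$.

\begin{lem}\label{lem:wedge}
If $P,Q\ge0$, then $P\wedge Q\ge0$. If $-P\le A\le P$, then $|A\wedge A|\le P\wedge P$.
\end{lem}
\begin{proof}
The first claim follows from the Cauchy-Schwarz and AM-GM inequalities. Apply it to $(P-A)\wedge(P+A)$, and to $(P+A)\wedge(P+A)+(P-A)\wedge(P-A)$, to get the second.
\end{proof}

\begin{lem}\label{lem:formulas}
(1) Let $\hat g=g+t\sum_adf_a^2$ with $t\ge0$, and let $G_{ab}=\langle\nabla f_a,\nabla f_b\rangle$. Then
\begin{equation}\label{eq:graph}
R_{\hat g}=R_g+t\sum_{a,b}\big((I+tG)^{-1}\big)_{ab}\,\nabla^2f_a\wedge\nabla^2f_b .
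\end{equation}
For a single function $f$, the $\hat g$-Hessian of $f$ is $\nabla^2f/(1+t|\nabla f|^2)$.

(2) Let $g_0,g_1$ be metrics, $\Gamma=\nabla^{g_1}-\nabla^{g_0}$ and $b=(g_0^{-1}+g_1^{-1})^{-1}$. Then
\begin{equation}\label{eq:sum}
(R_{g_0+g_1}-R_{g_0}-R_{g_1})(y,z)=b(\Gamma(y,y),\Gamma(z,z))-b(\Gamma(y,z),\Gamma(y,z)).
\end{equation}

(3) For a smooth function $\phi$,
\begin{equation}\label{eq:conf}
e^{-2\phi}R_{e^{2\phi}g}=R_g-2\nabla^2\phi\wedge g+2\,d\phi^2\wedge g-|d\phi|^2g\wedge g .
\end{equation}
\end{lem}

\subsection{Cones and volume ratio}\label{sec:cones}
Let $C^*=(0,\infty)\times\Sigma$ and $g=dr^2+r^2h$. Then $\sec(g)\ge0$ if and only if $\sec(h)\ge1$. A function $f=r\phi$, with $\phi$ a function on $\Sigma$, is called \emph{homogeneous}. Its Hessian is $r(\nabla_h^2\phi+\phi h)$.

Let $f_a$ be smooth homogeneous functions, let $c\ge0$, and suppose that $\hat g=cg+\sum df_a^2$ is positive definite. Put $\rho^2=cr^2+\sum f_a^2$. Then $\hat g(r\partial_r,\cdot)=\rho\,d\rho$, and dilations are homotheties of $\hat g$. Hence $\hat g=d\rho^2+\rho^2\hat h$ for a metric $\hat h$ on $\Sigma$, the \emph{cross section} of $\hat g$. Its volume ratio is
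\begin{equation}\label{eq:gauss}
\hat v=(2\pi)^{-n/2}\int_{C^*}e^{-\rho^2/2}\,d\vol_{\hat g}.
\end{equation}

\subsection{Smoothing distance functions}
We use the Riemannian convolution of Greene and Wu in the following form.

\begin{prop}[\cite{GW73,GW79}]\label{prop:GW}
Let $\phi$ be Lipschitz and $\psi$ continuous near a compact subset $K$ of a Riemannian manifold. Suppose that $(\phi\circ\gamma)''\ge\psi\circ\gamma$ weakly along unit speed geodesics $\gamma$. Then for every $\eta>0$ there is a smooth $\phi_\eta$ near $K$ with $|\phi_\eta-\phi|<\eta$ and $\nabla^2\phi_\eta\ge(\psi-\eta)g$.
\end{prop}

\begin{lem}\label{lem:linear}
Let $\sec(h)\ge1$, $p_1,\dots,p_k\in\Sigma$ and $\eta>0$. Put $\ell_a(r,x)=r\cos|p_ax|$. There are smooth, homogeneous, convex functions $f_a$ on $C^*$ with
\begin{equation}\label{eq:linear}
|f_a-\ell_a|\le\eta r,\qquad\langle\nabla f_a,\nabla f_b\rangle\le\cos|p_ap_b|+\eta\quad\text{for all }a,b.
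\end{equation}
\end{lem}
\begin{proof}
By Toponogov comparison, $\phi=\cos|p_a\,\cdot\,|$ satisfies $\phi''\ge-\phi$ along geodesics. Apply Proposition \ref{prop:GW} with error $1/j$, add the constant $2/j$, and multiply by $r$. This gives smooth homogeneous convex functions $f_{a,j}\to\ell_a$.

By convexity, their gradients are uniformly bounded. Suppose that $x_j\to x$ in $\{r=1\}$ and $\nabla f_{a,j}(x_j)\to\xi_a$. Then $\xi_a$ is a subgradient of $\ell_a$ at $x$. By the first variation formula, it lies in the convex hull of the unit vectors
\[
\cos|p_ax|\,\partial_r+\sin|p_ax|\,\theta,
\]
where $\theta$ runs over the directions of minimal geodesics from $x$ to $p_a$. By hinge comparison, two such vectors for $p_a$ and $p_b$ have inner product at most $\cos|p_ap_b|$. So $\langle\xi_a,\xi_b\rangle\le\cos|p_ap_b|$. By compactness and homogeneity, \eqref{eq:linear} holds for large $j$.
\end{proof}

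\subsection{Strictly convex functions and gluing}
The next statement is Perelman's construction, followed by Proposition \ref{prop:GW}.

\begin{prop}[\cite{PerMorse,Kap}; see also {\cite[Section 4.2]{JL}}]\label{prop:convex}
Let complete $n$-manifolds $(M_i,g_i,x_i)$ with $\sec\ge\kappa$ converge to an $n$-dimensional space. There are $\rho,L>0$ and, for large $i$, smooth functions $\psi_i$ on $B(x_i,\rho)$ with $|\psi_i|+|d\psi_i|\le L$ and $\nabla^2\psi_i\ge g_i$.
\end{prop}

Second fundamental forms $II$ of boundaries are taken so that Euclidean balls have $II>0$.

\begin{prop}[\cite{RW}; compare \cite{Kos}]\label{prop:glue}
Let two manifolds with $\sec>0$ be glued by an isometry of compact boundary components, and suppose that the sum of the two second fundamental forms is positive. Then the glued metric can be changed, in an arbitrarily small neighborhood of the seam, to a smooth metric with $\sec>0$.
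\end{prop}

\section{Packing, volume ratio, deformation to the round sphere}

\subsection{Convex functions with obtuse gradients}
We recall two facts of linear algebra.

\begin{lem}\label{lem:alg}
(1) If a positive definite symmetric matrix $A$ has non-positive off-diagonal entries, then all entries of $A^{-1}$ are non-negative.

(2) If $\xi_1,\dots,\xi_{k+1}$ have pairwise negative inner products, then $\xi_1,\dots,\xi_k$ are linearly independent.
\end{lem}
\begin{proof}
(1) For large $c$, the matrix $B=I-A/c$ has non-negative entries and norm $<1$. Then $A^{-1}=c^{-1}\sum_{j\ge0}B^j$.

(2) Write a linear relation as $z=\sum_{a\in I}c_a\xi_a=\sum_{b\in J}c_b\xi_b$, with positive coefficients and disjoint $I,J\subset\{1,\dots,k\}$. Then $|z|^2\le0$. Pairing $z=0$ with $\xi_{k+1}$ shows that $I$ and $J$ are empty.
\end{proof}

\begin{prop}\label{prop:obtuse}
Let $g$ be a metric with $\sec\ge0$, not necessarily complete. Let $f_1,\dots,f_k$ be smooth convex functions with $\langle\nabla f_a,\nabla f_b\rangle\le0$ for $a\ne b$. Then $g+t\sum df_a^2$ has $\sec\ge0$ for all $t\ge0$.
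\end{prop}
\begin{proof}
By Lemma \ref{lem:alg}, the entries of $(I+tG)^{-1}$ are non-negative. By Lemma \ref{lem:wedge}, every term of \eqref{eq:graph} is non-negative.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sphere}}

\textbf{Step 1.} \emph{The conclusion holds if there are $n+1$ points at mutual distances $>\pi/2$.}

Lemma \ref{lem:linear} gives homogeneous convex functions $f_1,\dots,f_{n+1}$ whose gradients have pairwise negative inner products. By Lemma \ref{lem:alg}, $F=(f_1,\dots,f_n):C^*\to\bR^n$ is a local diffeomorphism. Consider the cone metrics
\begin{equation}
g_s=(1-s)g+s\sum_{a=1}^ndf_a^2,\qquad0\le s\le1.
\end{equation}
For $s<1$ they have $\sec\ge0$ by Proposition \ref{prop:obtuse}, and $g_1$ is flat. So their cross sections $h_s$ form a smooth path with $\sec\ge1$ and $h_0=h$. The map $F/|F|$ is a local isometry from $(\Sigma,h_1)$ to $S^{n-1}(1)$. It is a covering, hence an isometry.

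If $v$ is close to $1$, then $\Sigma$ is Gromov-Hausdorff close to $S^{n-1}(1)$ by \cite{OSY} or Theorem \ref{thm:JL}. The vertices of a regular simplex then give the required $n+1$ points. So the conclusion holds for $v>1-\eps(n)$.

\textbf{Step 2.} Now assume \eqref{eq:pack}. Choose $f_1,\dots,f_n$ by Lemma \ref{lem:linear}, with $\eta$ so small that the gradients have pairwise negative inner products and that $f_a(q)<0$ for $a<n$, where $q=(1,p_n)$. By Lemma \ref{lem:alg}, $F=(f_1,\dots,f_{n-1})$ is a submersion on $C^*$. \emph{We claim that $F^{-1}(0)$ contains at least two radial rays.}

Let $V$ be the vector field in the span of $\nabla f_1,\dots,\nabla f_{n-1}$ with
\[
df_a(V)=-f_a(q)\quad(a\le n-2),\qquad df_{n-1}(V)=0.
\]
Its length is invariant under dilations, hence bounded. Along its integral curve from $q$, $f_{n-1}$ is a non-zero constant, so the curve stays away from the apex. At time $1$ it reaches a point $q'$ of
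\[
Z=\{f_1=\dots=f_{n-2}=0\}
\]
with $f_{n-1}(q')<0$.

The surface $Z$ is the cone over a union of closed curves in $\Sigma$. Write the component of $\nabla f_{n-1}$ normal to $Z$ as $\sum_{a\le n-2}\mu_a\nabla f_a$. The vector $(\mu_a)$ is obtained by applying the inverse Gram matrix of $\nabla f_1,\dots,\nabla f_{n-2}$ to a vector with negative entries. So $\mu_a\le0$ by Lemma \ref{lem:alg}. Therefore the intrinsic Hessian satisfies
\begin{equation}
\nabla_Z^2f_{n-1}=\Big(\nabla^2f_{n-1}-\sum_{a\le n-2}\mu_a\nabla^2f_a\Big)\Big|_{TZ}\ge0 .
\end{equation}
Let $\phi$ be the restriction of $f_{n-1}$ to the closed curve whose cone contains $q'$, parametrized by arc length. Then $\phi''+\phi\ge0$, so $\int\phi\ge0$. Since $\phi$ takes a negative value, it has at least two zeros. This proves the claim.

\textbf{Step 3.} The cross sections of $g+t\sum_{a<n}df_a^2$, $t\ge0$, have $\sec\ge1$ by Proposition \ref{prop:obtuse}. Let $v_t$ be their volume ratios, and let $G$ be the Gram matrix of $\nabla f_1,\dots,\nabla f_{n-1}$. The volume density relative to $g$ is
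\[
\sqrt{\det(I+tG)}\ge t^{(n-1)/2}\sqrt{\det G}.
\]
By \eqref{eq:gauss} and the coarea formula,
\begin{equation}
v_t\ge(2\pi)^{-n/2}\int_{\bR^{n-1}}e^{-|y|^2/2}\int_{F^{-1}(y/\sqrt t)}e^{-r^2/2}\,d\mathcal H^1\,dy .
\end{equation}
Since $F$ is a submersion, every compact part of $F^{-1}(0)$ is a smooth limit of parts of the nearby fibers. By Step 2, for each $y$ the inner integral has lower limit at least $2\int_0^\infty e^{-r^2/2}dr=\sqrt{2\pi}$ as $t\to\infty$. Fatou's lemma gives $\liminf v_t\ge1$.

So Step 1 applies to the cross section at some large $t$. We join the two paths and reparametrize to get a smooth one. \qed

\section{Gromov-Hausdorff convergence, isotopy}\label{sec:stab}

\subsection{A function whose Hessian dominates the connection}
Let $g_0,g$ be metrics on the same manifold and $\Gamma=\nabla^g-\nabla^{g_0}$. We write $\nabla_0^2$ for the $g_0$-Hessian and take norms with respect to $g_0$. We say that $g$ is \emph{$\eta$-dominated} by a smooth function $u$ if
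\begin{equation}\label{eq:dom}
|g-g_0|+|u|+|du|\le\eta,\qquad|\Gamma(z,z)|\le\nabla_0^2u(z,z)+\eta|z|^2\quad\text{for all }z .
\end{equation}

\begin{prop}\label{prop:dom}
Let complete $m$-manifolds $(M_i,g_i)$ with $\sec\ge\kappa$ converge in the pointed sense to $X$. Let $N\subset X$ be an open set which is a smooth Riemannian $m$-manifold with metric $g_0$, and let $U$ be open and relatively compact in $N$. Then, for large $i$, there are smooth embeddings $\iota_i:U\to M_i$, converging to the identity of $U$, such that $\iota_i^*g_i$ is $\eta_i$-dominated by some $u_i$, where $\eta_i\to0$. If $y_i\in M_i$ converge to a point of $U$, then $y_i\in\iota_i(U)$ for large $i$.
\end{prop}

\begin{proof}
Multiply all metrics by $\rho^{-2}$, with $\rho$ small and fixed. Let $U_t$ be the $t$-neighborhood of $U$ in the new metric. We may assume that $U_{20}$ is relatively compact in $N$, that the injectivity radius on $U_{10}$ is at least $10$, and that $|\kappa|\le\theta$ and $|\sec(g_0)|\le\theta$ on $U_{20}$, where $0<\theta=O(\rho^2)$. Below, $C$ and $C_1$ depend only on $m$, and $o(1)$ refers to $i\to\infty$ with $\rho$ fixed.

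\textbf{Step 1.} \emph{An embedding of the limit.}
Let $\{p_j\}_{j=1}^J$ be a maximal $\frac1{10}$-separated subset of $U_5$, and $f^j=\frac12|p_j\,\cdot\,|^2$. On $B(p_j,4)$ we have $|\nabla_0^2f^j-g_0|\le C\theta$. Fix a smooth non-increasing function $\chi$ with $\chi'=-1$ on $(-\infty,2]$ and $\chi=0$ on $[3,\infty)$. Put
\[
\Phi^j=\chi(f^j),\qquad\Phi=(\Phi^1,\dots,\Phi^J).
\]
Each point lies in at most $C$ of the balls $B(p_j,3)$, which contain the supports. If $y\in U_2$ and $e\in T_yN$ is a unit vector, choose $p_j$ within $\frac1{10}$ of $\exp_ye$. Then $\nabla\Phi^j(y)=\exp_y^{-1}p_j$, so
\begin{equation}\label{eq:span}
d\Phi^j(e)\ge\tfrac12 .
\end{equation}
Thus $\Phi$ is an immersion on $U_2$. It is also injective there. Indeed, if $y'=\exp_y(te)$ with $0<t\le\frac15$, the same $j$ gives $f^j(y')\le f^j(y)-t/2+t^2<f^j(y)$. If $|yy'|>\frac15$, take $p_j$ within $\frac1{10}$ of $y$. Let $\Pi$ be the nearest point projection onto $\Phi(U_{3/2})$. It is smooth near $\Phi(\overline{U_1})$.

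\textbf{Step 2.} \emph{The maps $\iota_i$.}
Lift $p_j$ to $p_{j,i}\in M_i$. By Hessian comparison and Proposition \ref{prop:GW}, there are smooth functions $f_i^j$ on $B(p_{j,i},4)$, converging uniformly to $f^j$, with
\begin{equation}\label{eq:semi}
\nabla_{g_i}^2f_i^j\le(1+C\theta)g_i .
\end{equation}
By \eqref{eq:semi}, their gradients are uniformly bounded on $B(p_{j,i},\frac72)$. Put $\Phi_i^j=\chi(f_i^j)$, extended by zero, and $\Phi_i=(\Phi_i^j)_j$.

Let $y_i\to y\in\overline{U_1}$. We claim that there are linear isometries $I_i:T_yN\to T_{y_i}M_i$ with
\begin{equation}\label{eq:grad}
df_i^j\circ I_i\to df^j\quad\text{whenever }|p_jy|\le3 .
\end{equation}
Take an orthonormal basis $e_k$ of $T_yN$. Let $\xi_k^\pm$ be the directions of minimal geodesics from $y_i$ to lifts of $\exp_y(\pm te_k)$. The following statements hold up to errors that vanish as $i\to\infty$ and then $t\to0$. By Toponogov comparison, $\angle(\xi_k^+,\xi_k^-)=\pi$ and all other angles are $\ge\pi/2$. So the $\xi_k^+$ form an orthonormal basis, and $\xi_k^-=-\xi_k^+$. By \eqref{eq:semi} and uniform convergence, $df_i^j(\xi_k^\pm)\ge\pm df^j(e_k)$. Hence $df_i^j(\xi_k^+)=df^j(e_k)$. Letting $t=t_i\to0$ slowly gives \eqref{eq:grad}.

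Realize the convergence in a common metric space. On the set of points of $M_i$ at distance $<1$ from $U$, define $F_i=\Phi^{-1}\circ\Pi\circ\Phi_i$. These maps converge to the identity, and $dF_i\circ I_i\to\mathrm{id}$ by \eqref{eq:grad}. So, for large $i$, $F_i$ is a local diffeomorphism with $F_i^*g_0=(1+o(1))g_i$.

Let $y\in U$ and let $y_i$ be a lift of $y$. Lifting radial geodesics gives an inverse branch of $F_i$ on $B(F_i(y_i),\frac12)$. By uniqueness of lifts, its image contains $B(y_i,\frac14)$. All preimages of $y$ lie in the latter ball, so $y$ has exactly one preimage. Thus $F_i:F_i^{-1}(U)\to U$ is a diffeomorphism. Let $\iota_i$ be its inverse. The last assertion of the proposition is clear.

\textbf{Step 3.} \emph{The bound on $\Gamma$.}
Identify $U$ with $\iota_i(U)$. Then $g_i\to g_0$ uniformly, and $w^j=\Phi_i^j-\Phi^j\to0$ in $C^1$. Put
\[
P^j=\nabla_{g_i}^2\Phi_i^j-\nabla_0^2\Phi^j .
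\]
Since $\chi'\le0$, \eqref{eq:semi} and \eqref{eq:grad} give $P^j\ge-C\theta g_0$ for large $i$. Also $P^j=0$ outside $B(p_j,3)$, and
\begin{equation}\label{eq:w}
\nabla_0^2w^j=P^j+d\Phi_i^j\circ\Gamma .
\end{equation}
By the definition of $\Pi$, we have $\sum_jw^j\nabla\Phi^j=0$. Differentiate this twice in a unit direction $z$. By \eqref{eq:w},
\[
\sum_j\big[P^j(z,z)+d\Phi_i^j(\Gamma(z,z))\big]\nabla\Phi^j=o(1).
\]
Take the inner product with $\Gamma(z,z)$ and use \eqref{eq:span}. For large $i$ we get
\begin{equation}\label{eq:Gamma}
|\Gamma(z,z)|\le C_1\sum_j|P^j(z,z)|+o(1)\le C_1\sum_jP^j(z,z)+C\theta .
\end{equation}

\textbf{Step 4.} \emph{The function $u$.}
By \eqref{eq:span}, the convex hull of the vectors $\nabla\Phi^j(y)$ contains the ball of radius $\frac12$. So $-\sum_j\nabla\Phi^j(y)$ is a combination of them with coefficients in $[0,C]$. A partition of unity gives smooth functions $\nu_j$ near $\overline U$, independent of $i$, with
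\[
1\le\nu_j\le C,\qquad\Big|\sum_j\nu_j\nabla\Phi^j\Big|\le\frac1{4C_1}.
\]
Put $u=2C_1\sum_j\nu_jw^j$. Then $u\to0$ in $C^1$. By \eqref{eq:w} and \eqref{eq:Gamma}, for unit $z$ and large $i$,
\begin{equation}
\nabla_0^2u(z,z)\ge2C_1\sum_jP^j(z,z)-|\Gamma(z,z)|-C\theta\ge|\Gamma(z,z)|-C\theta .
\end{equation}
In the original scale this reads
\[
|\Gamma(z,z)|\le\nabla_0^2(\rho u)(z,z)+C\theta\rho^{-1}|z|^2 .
\]
Since $\theta\rho^{-1}=O(\rho)$, we finish by letting $\rho=\rho_i\to0$ slowly.
\end{proof}

\subsection{Proof of Theorem \ref{thm:stab}}
The limit metric has $\sec\ge\kappa$. Apply Proposition \ref{prop:dom} with $U=N=X$. Then the $\iota_i$ are diffeomorphisms, and the theorem follows from the next lemma.

\begin{lem}\label{lem:path}
Let $g_0,g$ be metrics with $\sec\ge\kappa$ on an $m$-manifold. Suppose that $g$ is $\eta$-dominated by $u$, with $\eta\le\eta(m)$. Put $\sigma=s(1-s)$ and
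\begin{equation}\label{eq:path}
\tilde g_s=e^{-2\sigma u}\big((1-s)g_0+sg+16m\sigma\,du^2\big),\qquad0\le s\le1.
\end{equation}
Then $\sec(\tilde g_s)\ge\kappa-C\eta$ and $|\partial_s\tilde g_s|\le C\eta$, where $C=C(m,\kappa)$.
\end{lem}

\begin{proof}
The second bound follows from \eqref{eq:dom}. For the first, let $0<s<1$, and put $P=\nabla_0^2u+\eta g_0$ and $g_s=(1-s)g_0+sg$. Thus $|\Gamma(z,z)|\le P(z,z)$.

Apply \eqref{eq:sum} to $(1-s)g_0$ and $sg$. Here $0\le b\le2\sigma g_0$. Diagonalize $b$ in a $g_0$-orthonormal basis and apply Lemma \ref{lem:wedge} to each component of $\Gamma$. This gives
\begin{equation}\label{eq:p1}
R_{g_s}\ge(\kappa-C\eta)\,g_0\wedge g_0-2m\sigma\,P\wedge P .
\end{equation}

By the Koszul formula, $\Gamma_s=\nabla^{g_s}-\nabla^{g_0}$ satisfies $g_s(\Gamma_s,\cdot)=s\,g(\Gamma,\cdot)$. So $|\Gamma_s(z,z)|\le2P(z,z)$. Since $|du|\le\eta$,
\[
\nabla_{g_s}^2u=\nabla_0^2u-du\circ\Gamma_s=P_s-\eta g_0,\qquad\text{where }\tfrac12P\le P_s\le2P .
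\]
By Lemma \ref{lem:wedge},
\[
\nabla_{g_s}^2u\wedge\nabla_{g_s}^2u\ge\tfrac14P\wedge P-4\eta\,P\wedge g_0 .
\]
Let $\hat g=g_s+16m\sigma\,du^2$. In \eqref{eq:graph}, this expression is multiplied by a number between $8m\sigma$ and $16m\sigma$. So the last term of \eqref{eq:p1} is absorbed, and
\begin{equation}\label{eq:p2}
R_{\hat g}\ge(\kappa-C\eta)\,g_0\wedge g_0-64m\sigma\eta\,P\wedge g_0 .
\end{equation}

Finally, $\nabla_{\hat g}^2u\ge\frac14P-\eta g_0$ and $\hat g\ge\frac12g_0$. By \eqref{eq:conf} with $\phi=-\sigma u$,
\[
e^{2\sigma u}R_{\tilde g_s}\ge R_{\hat g}+\tfrac\sigma4\,P\wedge g_0-C\eta\,g_0\wedge g_0 .
\]
For $\eta\le1/(256m)$ the last term of \eqref{eq:p2} is absorbed too. Since $|\tilde g_s-g_0|\le C\eta$, the lemma follows.
\end{proof}

\section{Cone over $\Sigma$, cone at infinity}

\subsection{Moving the cross section}

\begin{lem}\label{lem:move}
Let $h_s$, $0\le s\le1$, be a smooth path of metrics on $\Sigma$ with $\sec\ge1$ and $-2Kh_s\le\partial_sh_s\le2Kh_s$. If $C(\Sigma,h_0)$ is fillable, then $C(\Sigma,\lambda^2h_1)$ is fillable for $0<\lambda<e^{-K}$.
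\end{lem}

\begin{proof}
Choose $K<K_1<K_2$ and $\lambda_0<1$ with $\lambda<\lambda_0e^{-K_2}$. Reparametrize the path so that it is smooth on $\bR$, constant for $s\le0$ and for $s\ge1$, and satisfies the derivative bound with $K_1$ in place of $K$. Let the given filling be $dr^2+r^2h_0$ for $r>r_0$.

Let $\eps>0$ be small and $\mu=K_2\eps$. Choose $T$ with $\lambda_0^{1/\mu}T>r_0$, and put $I=[T,Te^{1/\eps}]$. The function $\lambda_0T^\mu r^{1-\mu}$ crosses the function $r$ at $\lambda_0^{1/\mu}T<T$. At the right end of $I$ its slope is $(1-\mu)\lambda_0e^{-K_2}>\lambda$. By rounding two corners we get a smooth concave function $f$ on $(r_0,\infty)$ with
\[
f=r\ \text{ near }r_0,\qquad f=\lambda_0T^\mu r^{1-\mu}\ \text{ on }I,\qquad f'=\lambda\ \text{ for large }r .
\]
Replace the metric on $\{r>r_0\}$ by
\begin{equation}
dr^2+f(r)^2h_{s(r)},\qquad s(r)=\eps\log(r/T).
\end{equation}
For large $r$ this is the end of $C(\Sigma,\lambda^2h_1)$. Outside $I$ it is a warped product with $f''\le0$ and $0<f'\le1$, so it has $\sec\ge0$.

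On $I$ we have $f\le\lambda_0r$. The shape operator of the level sets of $r$ is
\[
S=\frac{1-\mu+\eps B}{r},\qquad B=\tfrac12h_s^{-1}\partial_sh_s,\qquad B\le K_1 .
\]
Let $e_1,e_2$ be orthonormal and tangent to a level set. The Riccati, Gauss and Codazzi equations give, with constants $c,C>0$ independent of small $\eps$,
\begin{gather*}
R(\cdot,\partial_r)\partial_r=-\partial_rS-S^2=\frac{\eps(K_2-B)+O(\eps^2)}{r^2}\ge\frac{c\eps}{r^2},\\
\sec(e_1,e_2)\ge\frac1{f^2}-\frac{1+C\eps}{r^2}\ge\frac c{f^2},\qquad|R(\partial_r,e_2,e_2,e_1)|\le\frac{C\eps}{rf}.
\end{gather*}
Every plane has an orthonormal basis of the form $a\partial_r+be_1$, $e_2$. Its curvature is at least
\[
c\eps\frac{a^2}{r^2}+c\frac{b^2}{f^2}-2C\eps\frac{|ab|}{rf},
\]
which is non-negative when $C^2\eps\le c^2$.
\end{proof}

\subsection{Convex discs near a smoothable cone}

\begin{prop}\label{prop:disc}
Suppose that $C(\Sigma,h)$ is smoothable. Then there are smooth metrics $h_i$ on $\Sigma$, converging uniformly to $h$, with the following properties.

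(1) $\sec(h_i)\ge1-o(1)$.

(2) $h_i$ is joined to a round metric by a path with $\sec>0$.

(3) $(\Sigma,h_i)$ is the boundary of a disc with $\sec>0$ and $II\ge(1-o(1))h_i$.
\end{prop}

\begin{proof}
Let $(M_i,g_i,x_i)$ converge to the cone, with $x_i$ converging to the apex. Let $g_0=dr^2+r^2h$. The cone is invariant under scaling. So, scaling up by factors that tend slowly to infinity, we may assume $\sec(g_i)\ge-\eps_i$ with $\eps_i\to0$. After one more fixed rescaling, we may assume that the functions $\psi_i$ of Proposition \ref{prop:convex} are defined on $B(x_i,3)$.

Apply Proposition \ref{prop:dom} to $U=\{\frac14<r<3\}$, and identify $U$ with $\iota_i(U)$. For large $i$ this set contains $B(x_i,2)\setminus B(x_i,\frac3{10})$. Put $q_i=\frac12r^2+4u_i$. Then $|dq_i|\le4$, and \eqref{eq:dom} gives
\begin{equation}\label{eq:q}
\nabla_{g_i}^2q_i=g_0+4\nabla_0^2u_i-dq_i\circ\Gamma\ge(1-4\eta_i)g_0 .
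\end{equation}
Let $\beta$ be a smooth convex function which is constant on $(-\infty,\frac18]$ and equals $t$ for $t\ge\frac14$. Then $\beta(q_i)$ extends, as a constant on $B(x_i,\frac13)$, to a smooth convex function on $B(x_i,2)$. Choose positive $\tau_i\to0$ with $\eps_i/\tau_i^3\to0$, and put
\begin{equation}
H_i=\beta(q_i)+\tau_i\psi_i,\qquad D_i=\{H_i\le\tfrac12\}\subset B(x_i,2).
\end{equation}
Then $\nabla^2H_i\ge\tau_ig_i$ and $|dH_i|\le C$, with $C$ independent of $i$.

On $B(x_i,\frac45)$ we have $H_i<\frac12$. Where $r\ge\frac34$, $H_i\to\frac12r^2$ in $C^1$. So $D_i$ is compact, and $\partial D_i$ is a radial graph over $\Sigma$ that converges to $\{r=1\}$ in $C^1$. Its induced metric $h_i$ converges uniformly to $h$. By \eqref{eq:q}, $II\ge(1-o(1))h_i$. The Gauss equation gives (1).

All critical points of $H_i$ are non-degenerate minima. By Morse theory, $D_i$ is a disjoint union of discs, one for each critical point in $D_i$. Since $\partial D_i$ is connected, there is exactly one. The regular level sets in $D_i$ have principal curvatures $\ge\tau_i/C$, so their sectional curvature is at least $\tau_i^2/C^2-\eps_i>0$. They form a smooth family. Near the minimum they converge smoothly, after rescaling, to a Euclidean ellipsoid, which is joined to the unit sphere through ellipsoids. This gives (2).

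By \eqref{eq:graph}, the metric $\hat g_i=g_i+\tau_i\,dH_i^2$ on $D_i$ satisfies
\[
R_{\hat g_i}\ge(\tfrac12\tau_i^3-\eps_i)\,g_i\wedge g_i .
\]
So it has $\sec>0$ for large $i$. It induces $h_i$ on the boundary, and it divides $II$ by $(1+\tau_i|dH_i|^2)^{1/2}=1+o(1)$. This gives (3).
\end{proof}

\subsection{Proof of Theorem \ref{thm:cone}}
(1) Fix $\lambda<\lambda_1<\lambda_2<1$, and take $h_i$ from Proposition \ref{prop:disc}. Let $f$ be a smooth concave function on $[0,\infty)$ with $f(0)=1$, $f'(0)=\lambda_2$, $f''(0)<0$, and $f'=\lambda_1$ for large $t$. For large $i$, the metric $dt^2+f(t)^2h_i$ has $\sec\ge0$, and it has $\sec>0$ near $t=0$. Its boundary has $II=-\lambda_2h_i$. Attach the disc of Proposition \ref{prop:disc}(3), and apply Proposition \ref{prop:glue} near the seam. This shows that $C(\Sigma,\lambda_1^2h_i)$ is fillable.

Apply Theorem \ref{thm:stab} to $(\Sigma,h_i)\to(\Sigma,h)$ with $\kappa=\lambda_2^2$. For large $i$, it gives a path from a metric isometric to $\lambda_1^2h_i$ to $\lambda_1^2h$. This path has $\sec\ge1$ and satisfies the derivative bound of Lemma \ref{lem:move} with $K=o(1)$. So $C(\Sigma,\lambda^2h)$ is fillable.

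(2) Assume (a). Multiply the path by a small constant so that it has $\sec\ge1$, and join its round end to the unit round metric by scaling. The cone over the unit round metric is filled by $\bR^n$. So Lemma \ref{lem:move} gives (b).

Clearly (b) implies (c), and (c) implies (d).

Assume (d), and apply Proposition \ref{prop:disc} to $\lambda^2h$. By Theorem \ref{thm:stab} with $\kappa=\frac12$, for large $i$ there is a path with $\sec>0$ from $\lambda^2h$ to a metric isometric to $h_i$. Together with Proposition \ref{prop:disc}(2), this gives (a). \qed

\section{Volume ratio, cone at infinity: quantitative version}\label{sec:quant}

\subsection{The linear part of the curvature}
Let $e$ be the Euclidean metric. In this section norms are Euclidean unless stated otherwise. For a symmetric $2$-tensor $g$ on an open subset of $\bR^n$ and constant vectors $y,z,w$, put
\begin{align*}
L_g(y,z)&=\partial_y\partial_zg(y,z)-\tfrac12\partial_y^2g(z,z)-\tfrac12\partial_z^2g(y,y),\\
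\gamma_g(y,z)(w)&=\tfrac12\big[\partial_yg(z,w)+\partial_zg(y,w)-\partial_wg(y,z)\big].
\end{align*}
Both are linear in $g$, with constant coefficients. For a function $u$, direct differentiation gives
\begin{equation}\label{eq:du2}
L_{du^2}=\partial^2u\wedge\partial^2u,\qquad\gamma_{du^2}(y,z)=\partial^2u(y,z)\,du .
\end{equation}
If $g$ is a metric, the coordinate formula for its curvature is
\[
R_g(y,z)=L_g(y,z)-g^{-1}(\gamma_g(y,y),\gamma_g(z,z))+g^{-1}(\gamma_g(y,z),\gamma_g(y,z)).
\]
Suppose that $g\ge\frac12e$, and that $|\gamma_g(z,z)|\le kP(z,z)$ for a symmetric form $P$ and all $z$. Diagonalizing $g$ and using Lemma \ref{lem:wedge}, we get
\begin{equation}\label{eq:RL}
|R_g-L_g|\le2nk^2\,P\wedge P .
\end{equation}

\subsection{Proof of Theorem \ref{thm:quant}}
If $\delta=0$, then $h$ is round. So let $\delta>0$ be small. Below, $C$ depends only on $n$.

\textbf{Step 1.} \emph{Coordinates.}
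Apply Lemma \ref{lem:linear}, with $\eta=\delta^2$, to the points $p_a,p_a^*$ of Theorem \ref{thm:JL}. We get homogeneous convex functions $f_a,f_a^*$ on $(C^*,g)$. By \eqref{eq:linear}, their gradients have $g$-length at most $1+\delta^2$, and $\langle\nabla f_a,\nabla f_a^*\rangle\le-1+C\delta^2$. Hence
\[
|\nabla f_a+\nabla f_a^*|_g\le C\delta,\qquad\big||\nabla f_a|_g-1\big|\le C\delta .
\]
For $a\ne b$, both $\langle\nabla f_a,\nabla f_b\rangle$ and $\langle\nabla f_a,\nabla f_b^*\rangle$ are at most $C\delta$. So $|\langle\nabla f_a,\nabla f_b\rangle|\le C\delta$.

Thus $F=(f_1,\dots,f_n)$ is a homogeneous local diffeomorphism. Since $F/|F|:\Sigma\to S^{n-1}$ is a covering, $F$ is a diffeomorphism onto $\bR^n\setminus\{0\}$. We use it as a chart. Then $|g-e|\le C\delta$, and the components of $\Gamma=\nabla^g-\nabla^e$ are $-\nabla^2f_a$. Put
\begin{equation}
u=2\sum_a(f_a+f_a^*),\qquad P=\partial^2u=\nabla^2u+du\circ\Gamma .
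\end{equation}
The function $u$ is homogeneous and $g$-convex. It satisfies $|du|\le C\delta$ and $\nabla^2u(z,z)\ge2|\Gamma(z,z)|$. Hence $P(z,z)\ge|\Gamma(z,z)|$, and $|\gamma_g(z,z)|\le2P(z,z)$.

\textbf{Step 2.} \emph{Convolution.}
Let $g'=g+8n\,du^2$. Since $R_g\ge0$, \eqref{eq:du2} and \eqref{eq:RL} give
\begin{equation}\label{eq:convexcond}
L_{g'}\ge0,\qquad|\gamma_{g'}(z,z)|\le3\,\partial^2u(z,z).
\end{equation}
The coefficients of $g'$ are homogeneous of degree $0$, and $u$ is homogeneous of degree $1$. Both are smooth away from the origin. As $n\ge3$, they belong to $W^{2,1}_{loc}(\bR^n)$. Therefore their convolutions $\bar g,\bar u$ with a standard non-negative mollifier satisfy \eqref{eq:convexcond} on all of $\bR^n$. Also $|d\bar u|\le C\delta$. Put
\begin{equation}
\tilde g=\bar g+32n\,d\bar u^2,\qquad\bar P=\partial^2\bar u .
\end{equation}
Then $|\tilde g-e|\le C\delta$, so $\tilde g$ is a complete smooth metric on $\bR^n$. By \eqref{eq:du2},
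\[
L_{\tilde g}\ge32n\,\bar P\wedge\bar P,\qquad|\gamma_{\tilde g}(z,z)|\le4\bar P(z,z).
\]
So $\sec(\tilde g)\ge0$ by \eqref{eq:RL}.

Blowing down $\tilde g$ amounts to shrinking the mollifier. The blow-downs are uniformly bi-Lipschitz to $e$, and they converge smoothly away from the origin to $g+40n\,du^2$. This cone is therefore the cone at infinity of $\tilde g$. In particular, it is smoothable.

\textbf{Step 3.} \emph{Returning to $h$.}
Let $h_s$ be the cross section of $g_s=g+40n(1-s)\,du^2$, so that $h_1=h$. Since $u$ is $g$-convex, $\sec(h_s)\ge1$ by \eqref{eq:graph}. By Section \ref{sec:cones},
\[
h_s=\rho_s^{-2}(g_s-d\rho_s^2),\qquad\rho_s^2=r^2+40n(1-s)u^2 .
\]
Since $|u|\le C\delta r$ and $|du|\le C\delta$, we have $-C\delta^2h_s\le\partial_sh_s\le C\delta^2h_s$. By Step 2 and Theorem \ref{thm:cone}(1), $C(\Sigma,(1-\delta^2)^2h_0)$ is fillable. Lemma \ref{lem:move}, applied to the path $(1-\delta^2)^2h_s$, proves the first assertion.

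For the second, let $\lambda=1-C(n)\delta^2$. For small $\delta$, the metric $\lambda^{-2}h$ has $\sec\ge1$, and its volume ratio is at least $1-\delta$. Apply the first assertion to it. \qed

\section{Appendix}
We verify Lemma \ref{lem:formulas}.

(1) Replacing $f_a$ by $\sqrt t\,f_a$, we may assume $t=1$. Then $\hat g$ is the metric of the graph of $(f_1,\dots,f_k)$ in the product with $\bR^k$. The vectors $N_a=(-\nabla f_a,e_a)$ form a basis of the normal space, with Gram matrix $I+G$. The vector valued second fundamental form has inner product $\nabla^2f_a$ with $N_a$. The Gauss equation gives \eqref{eq:graph}. For $k=1$, the $\hat g$-Hessian of $f$ is the vertical component of the second fundamental form, which is $\nabla^2f/(1+|\nabla f|^2)$.

(2) The metric $g_0+g_1$ is that of the diagonal in the product of $g_0$ and $g_1$. Its second fundamental form is the normal part of $(0,\Gamma)$. The normal part of $(0,\xi)$ has squared length
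\[
\min_\zeta\big[g_0(\zeta,\zeta)+g_1(\xi-\zeta,\xi-\zeta)\big]=b(\xi,\xi).
\]
The Gauss equation gives \eqref{eq:sum}.

(3) This is the usual formula for a conformal change of metric.

\end{document}
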